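\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\jx}{\langle x\rangle}

\begin{document}

\title{Unconditional bubbling for the energy-critical heat equation, and failure of fixed-profile soliton resolution in $\R^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We describe all $\dot H^1$ solutions of $u_t=\Delta u+|u|^{4/(d-2)}u$ in $\R^d$, $d\ge3$, with no assumption of size, sign, symmetry or boundedness. Either the energy tends to $-\infty$ in finite time, or the solution is bounded in $\dot H^1$ and decomposes into static solutions along a subsequence of every sequence of times tending to the maximal time. We then show that the static solutions cannot in general be chosen independently of the sequence. In $\R^4$ we construct a global solution with precompact orbit which oscillates forever between static solutions not related by any symmetry of the flow. Thus soliton resolution with fixed profiles is false for this equation.
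\end{abstract}

\noindent\textbf{Keywords:} Nonlinear Heat Equation, A Priori Bounds, Soliton Resolution, Non-uniqueness of Bubbles. \textbf{MSC:} 35K58, 35B40, 35B44, 35B45.

\tableofcontents

\section{Introduction}

This paper is about the focusing energy-critical heat equation in dimension $d\ge3$,
\begin{equation}\label{CP}
\left\{\begin{array}{l}
u_t=\Delta u+F(u),\qquad F(u)=|u|^{p-1}u,\quad p=\frac{d+2}{d-2},\\[2pt]
u(0)=u_0\in\dot H^1(\R^d;\C).
\end{array}\right.
\end{equation}
Each datum generates a solution on a maximal interval $[0,T)$, along which the energy
\[
E(u)=\int_{\R^d}\Big(\frac12|\nabla u|^2-\frac1{p+1}|u|^{p+1}\Big)dx
\]
does not increase. We set
\[
E_*=\lim_{t\to T}E(u(t))\in[-\infty,\infty).
\]
Both terms of the energy are unchanged by the maps
\[
f\mapsto f_{[\la,y]}(x)=\la^{-\frac{d-2}2}f\Big(\frac{x-y}{\la}\Big),\qquad \la>0,\ y\in\R^d.
\]
Two sequences of parameters $(\la_n^i,y_n^i)$ and $(\la_n^j,y_n^j)$ are called \emph{orthogonal} if
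\begin{equation}\label{orth}
\frac{\la_n^i}{\la_n^j}+\frac{\la_n^j}{\la_n^i}+\frac{|y_n^i-y_n^j|^2}{\la_n^i\la_n^j}\to\infty .
\end{equation}
A \emph{static solution} is a function $Q\in\dot H^1$ with $\Delta Q+F(Q)=0$. The least energy among the non-zero ones is attained by
\[
W(x)=\Big(1+\frac{|x|^2}{d(d-2)}\Big)^{-\frac{d-2}2}.
\]

Gustafson and Roxanas \cite{GR} proved that, for $d=4$, the conditions $E(u_0)\le E(W)$ and $\|\nabla u_0\|_2<\|\nabla W\|_2$ imply that $u$ is global and tends to zero in $\dot H^1$. Our first result removes every restriction on the data.

\begin{theorem}\label{main}
Let $d\ge3$ and $u_0\in\dot H^1(\R^d;\C)$. Exactly one of the following holds.
\begin{enumerate}
\item[\rm(I)] $E_*=-\infty$. Then $T<\infty$ and $\|\nabla u(t)\|_2\to\infty$ as $t\to T$.
\item[\rm(II)] $E_*>-\infty$. Then
\begin{equation}\label{bound}
\sup_{0\le t<T}\|\nabla u(t)\|_2<\infty .
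\end{equation}
If $T<\infty$, then $u(t)$ has a weak limit $u^*$ in $\dot H^1$ as $t\to T$; if $T=\infty$, put $u^*=0$. Every sequence $t_n\to T$ has a subsequence along which
\begin{equation}\label{resolution}
u(t_n)=u^*+\sum_{j=1}^J Q^j_{[\la_n^j,y_n^j]}+o_{\dot H^1}(1),
\end{equation}
with non-zero static solutions $Q^j$ and pairwise orthogonal parameters. Here $J\ge1$ if $T<\infty$. Moreover $\sum_jE(Q^j)=E_*-E(u^*)$, and
\begin{equation}\label{normlimit}
\lim_{t\to T}\|\nabla u(t)\|_2^2=\|\nabla u^*\|_2^2+d\,\big(E_*-E(u^*)\big).
\end{equation}
\end{enumerate}
In particular, every global solution is bounded in $\dot H^1$, and $\|\nabla u(t)\|_2$ always has a limit in $[0,\infty]$.
\end{theorem}

The new point is that \eqref{bound} is a conclusion. For real solutions which are \emph{assumed} to satisfy \eqref{bound}, the decomposition \eqref{resolution} is a recent theorem of Aryan \cite{Ar2}. For global solutions with data in $H^1\cap L^\infty$, the bound is due to Ishiwata \cite{Is}. We know of no earlier result excluding a finite-time singularity at which the kinetic and potential energies both diverge while their difference stays bounded.

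Theorem \ref{main} has the following consequences.

\begin{corollary}\label{cor}
Let $d\ge3$ and $u_0\in\dot H^1(\R^d;\C)$.
\begin{enumerate}
\item[\rm(a)] The solution is global and tends to $0$ in $\dot H^1$ if and only if $\liminf_{t\to T}\|\nabla u(t)\|_2<\|\nabla W\|_2$.
\item[\rm(b)] Let $E(u_0)\le E(W)$. If $\|\nabla u_0\|_2<\|\nabla W\|_2$, then $u$ is global and tends to $0$. If $\|\nabla u_0\|_2>\|\nabla W\|_2$, then $T<\infty$.
\item[\rm(c)] If $u_0\ge0$ and $E_*>-\infty$, there are $J\ge0$ and parameters $(\la_j(t),y_j(t))$, pairwise orthogonal as $t\to T$, such that $u(t)-u^*-\sum_{j=1}^JW_{[\la_j(t),y_j(t)]}\to0$ in $\dot H^1$.
\item[\rm(d)] If $u_0$ is real, $E(u_0)<2E(W)$ and $T=\infty$, there are $\iota\in\{-1,0,1\}$ and $\la(t),y(t)$ such that $u(t)-\iota W_{[\la(t),y(t)]}\to0$ in $\dot H^1$.
\end{enumerate}
\end{corollary}

Part (b) contains both main theorems of \cite{GR}, and does not need the assumption $u_0\in L^2$ made there for blow-up. In (c) and (d) the profiles do not depend on time. The soliton resolution conjecture, in its usual form, predicts that this is always so. Let us say that a solution in case (II) \emph{resolves with fixed profiles} if there are non-zero static solutions $Q^1,\dots,Q^J$ such that
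\begin{equation}\label{fixed}
u(t)=u^*+\sum_{j=1}^J c_j(t)\,\big(Q^j\circ O_j(t)\big)_{[\la_j(t),y_j(t)]}+o_{\dot H^1}(1)\qquad(t\to T),
\end{equation}
where $|c_j(t)|=1$, $O_j(t)\in O(d)$, and the parameters $(\la_j(t),y_j(t))$ are pairwise orthogonal as $t\to T$. Whether the profiles can be fixed for sign-changing solutions was left open in \cite{Ar2}. Our second result shows that they cannot, in the dimension considered in \cite{GR}.

\begin{theorem}\label{counter}
Let $d=4$. There is a sign-changing static solution $Q$ such that every $\dot H^1$-neighbourhood of $Q$ contains a real datum whose solution $u$ has the following properties.
\begin{enumerate}
\item[\rm(i)] $u$ is global, and $\{u(t):t\ge0\}$ is precompact in $\dot H^1$.
\item[\rm(ii)] The limit points of $u(t)$ as $t\to\infty$ include non-zero static solutions $Q'$ and $Q''$ with $\int (Q')^3\,dx=0$ and $\int(Q'')^3\,dx\ne0$.
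\item[\rm(iii)] $u$ does not resolve with fixed profiles.
\end{enumerate}
\end{theorem}

So the passage to subsequences in Theorem \ref{main} cannot be avoided, even for a solution which does not concentrate.

The proofs are arranged as follows. Section \ref{sec:tools} collects the tools.

In Section \ref{sec:bound} we prove \eqref{bound}. Compactness arguments are not available before the bound is known, so we estimate $u(t)$ directly at each fixed time. We resolve $u(t)$ in position and scale by the heat semigroup, and separate its large coefficients from its small ones. Finite dissipation forces the large coefficients to satisfy the static equation up to a small relative error. The small ones carry little potential energy. Hence the potential term cannot cancel the kinetic term.

In Section \ref{sec:res} we deduce \eqref{resolution}. This step follows the scheme of \cite{Ar2}. We include a short proof because our solutions are complex-valued.

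In Section \ref{sec:counter} we prove Theorem \ref{counter}. We start from a static solution with $\int Q^3=0$ which lies in a family of static solutions along which $\int Q^3$ changes sign. A small oscillating tail in the data then drives the solution back and forth in this family. Section \ref{sec:cor} contains the proof of Corollary \ref{cor}.

We close with related work. Decompositions into bubbles along well-chosen sequences go back to Struwe \cite{St}. Radial soliton resolution under \eqref{bound} was proved in \cite{Ar1}, and the analogue of \eqref{resolution} for the harmonic map flow in \cite{JLS}. For extensions of the threshold theorem of \cite{GR} see \cite{IT}, and for the dynamics near $W$ when $d\ge7$ see \cite{CMR}. Both kinds of finite-time singularity in Theorem \ref{main} occur. Type I blow-up has unbounded $L^{p+1}$ norm \cite{MS} and so belongs to (I), while the solutions of \cite{Sc} belong to (II).

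Non-unique bubbles were found by Topping \cite{To} for the harmonic map flow into specially constructed targets. Chen, Holmer and Shen \cite{CHS} recently disproved fixed-profile resolution for the energy-critical \emph{wave} equation in dimensions $3$ and $5$. They too move a nodal solution within its conformal orbit. Their mechanism, quadratic impulses from wave packets, differs from ours. The idea of steering a parabolic flow by the tail of its data comes from \cite{PY,GNT}. The effect of such tails on the scale of $W$ in $\R^4$ was predicted in \cite{FK} and established in \cite{WZZ}.

\begin{remark}
The limit points in Theorem \ref{counter} are conformal images of one another, but special conformal maps are not symmetries of \eqref{CP}. We do not know whether the profiles can always be fixed modulo the full conformal group. We also do not treat the analogue of Theorem \ref{counter} for $d\ne4$.
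\end{remark}

\section{Some analytical tools}\label{sec:tools}

We write $\|\cdot\|_q$ for the $L^q(\R^d)$ norm and $\ip fg=\operatorname{Re}\int f\bar g$. We put
\[
\beta=\frac{d-2}4,\qquad\text{so that}\qquad \beta(p-1)=1,\qquad \beta p=\beta+1=\frac d2-\beta .
\]

\subsection{Local theory}

We use the following standard facts; see \cite{We,BC,CMR} and \cite[Section 2.1]{GR}.

\begin{proposition}\label{lwp}
For $u_0\in\dot H^1$, problem \eqref{CP} has a unique maximal solution $u\in C([0,T);\dot H^1)$ which is classical for $t>0$, with $u$ and $\nabla u$ bounded on $I\times\R^d$ for each compact $I\subset(0,T)$. It depends continuously on $u_0$ on compact subintervals of $[0,T)$, and $T$ is a lower semicontinuous function of $u_0$. For $0\le t<T$,
\begin{equation}\label{dissip}
E(u(t))+\int_0^t\|u_t\|_2^2\,d\tau=E(u_0).
\end{equation}
\end{proposition}

When $E_*>-\infty$ we define $D(t)=\big(\int_t^T\|u_t\|_2^2\,d\tau\big)^{1/2}$. Then $D(t)\to0$ as $t\to T$, and
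\begin{equation}\label{L2}
\|u(t)-u(\tau)\|_2\le (t-\tau)^{1/2}D(\tau),\qquad \tau\le t<T.
\end{equation}

\subsection{Profile decomposition}

\begin{proposition}[G\'erard \cite{Ge}]\label{PD}
Let $(f_n)$ be bounded in $\dot H^1$. After extraction, there are profiles $\phi^j\in\dot H^1$ and pairwise orthogonal parameters $(\la_n^j,y_n^j)$ such that $(\la_n^j)^{2\beta}f_n(y_n^j+\la_n^j\,\cdot)\rightharpoonup\phi^j$, and the remainders $w_n^J=f_n-\sum_{j\le J}\phi^j_{[\la_n^j,y_n^j]}$ satisfy $\lim_{J\to\infty}\limsup_n\|w_n^J\|_{p+1}=0$. For each $J$,
\[
\|\nabla f_n\|_2^2=\sum_{j\le J}\|\nabla\phi^j\|_2^2+\|\nabla w_n^J\|_2^2+o(1),
\]
and the same identity holds for $\|\cdot\|_{p+1}^{p+1}$.
\end{proposition}

\subsection{Variational and weighted energy estimates}

The sharp Sobolev inequality reads
\begin{equation}\label{Sob}
\|f\|_{p+1}^{p+1}\le\Big(\frac{\|\nabla f\|_2}{\|\nabla W\|_2}\Big)^{p-1}\|\nabla f\|_2^2 .
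\end{equation}
Let $K(f)=\|\nabla f\|_2^2-\|f\|_{p+1}^{p+1}$. A non-zero static solution has $K(Q)=0$, and therefore
\begin{equation}\label{gap}
E(Q)=\tfrac1d\|\nabla Q\|_2^2\ge\tfrac1d\|\nabla W\|_2^2=E(W).
\end{equation}
If $Q$ is real and changes sign, the same argument applied to its positive and negative parts gives $E(Q)\ge2E(W)$.

The next lemma comes from the monotonicity formula of Giga and Kohn \cite{GK}.

\begin{lemma}\label{GK}
There is $A_0$, depending only on $d$ and $\|\nabla u_0\|_2$, such that for all $x\in\R^d$ and $0<s\le t<T$,
\begin{equation}\label{morrey}
\frac2s\int_{t-s}^{t-s/2}\int|u(\tau,y)|^{p+1}e^{-\frac{|x-y|^2}{2s}}\,dy\,d\tau\le A_0 .
\end{equation}
If $T=\infty$, then $E_*\ge0$.
\end{lemma}

\begin{proof}
For $0<\tau<t$ put $\sigma=-\log(t-\tau)$ and $w(\sigma,z)=(t-\tau)^\beta u(\tau,x+z\sqrt{t-\tau})$. Let $\rho=e^{-|z|^2/4}$ and
\[
\mathcal E=\int\Big(\frac12|\nabla w|^2+\frac\beta2|w|^2-\frac{|w|^{p+1}}{p+1}\Big)\rho\,dz,\qquad I=\int|w|^2\rho\,dz .
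\]
Since $w_\sigma=\rho^{-1}\nabla\cdot(\rho\nabla w)-\beta w+F(w)$, we have
\begin{equation}\label{GKid}
\mathcal E'=-\int|w_\sigma|^2\rho,\qquad \frac12I'=-2\mathcal E+\frac{p-1}{p+1}\int|w|^{p+1}\rho .
\end{equation}
Because $t<T$, both $\mathcal E$ and $I$ tend to $0$ as $\sigma\to\infty$. By H\"older and Sobolev, $\mathcal E\le C\|\nabla u(\tau)\|_2^2$. Letting $\tau\to0$ and using monotonicity, we get $0\le\mathcal E\le\mathcal E_0:=C\|\nabla u_0\|_2^2$.

By H\"older, $I'\ge-4\mathcal E_0+cI^{(p+1)/2}$. If the right side were ever positive, $I$ would increase from then on and could not tend to $0$. So $I\le(4\mathcal E_0/c)^{2/(p+1)}$. Now integrate the second identity in \eqref{GKid} over the $\sigma$-interval of length $\log2$ corresponding to $s/2\le t-\tau\le s$. This gives \eqref{morrey}, since $4(t-\tau)\ge2s$ there.

If $T=\infty$, fix $\tau$ and $x=0$, and let $t\to\infty$ in
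\[
0\le\mathcal E=\int\Big(\frac12|\nabla u(\tau)|^2-\frac{|u(\tau)|^{p+1}}{p+1}+\frac{\beta|u(\tau)|^2}{2(t-\tau)}\Big)e^{-\frac{|y|^2}{4(t-\tau)}}dy .
\]
The last term is $O(\|u(\tau)\|_{p+1}^2)$ uniformly in $t$, so it tends to $0$ by the density of $C_c$ in $L^{p+1}$. Thus $E(u(\tau))\ge0$.
\end{proof}

Case (I) of Theorem \ref{main} follows at once: if $E_*=-\infty$, then $T<\infty$ and $\|u(t)\|_{p+1}\to\infty$, hence $\|\nabla u(t)\|_2\to\infty$.

\section{Boundedness in the energy space}\label{sec:bound}

The aim of this section is the following.

\begin{theorem}\label{thm:bound}
If $E_*>-\infty$, then $\sup_{0\le t<T}\|\nabla u(t)\|_2<\infty$.
\end{theorem}

Fix $t_1\in(0,T)$ with $D:=D(t_1)\le1$, and let $t\in(t_1,T)$. Put
\[
f=u(t),\qquad S=t-t_1,\qquad P_s=e^{s\Delta/2},\qquad f_s=-\Delta P_sf .
\]
Then
\begin{equation}\label{calderon}
f=e^{S\Delta}f+\int_0^SP_sf_s\,ds,\qquad \int_0^\infty\|f_s\|_2^2\,ds=\|\nabla f\|_2^2 .
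\end{equation}
For $k>0$, let $F_k$ be the composition of $F$ with the nearest-point projection onto the disc $\{|z|\le k\}$. It is Lipschitz with constant $pk^{p-1}$, and
\begin{equation}\label{trunc}
|F_k|\le k^p,\qquad |F(z)-F_k(z)|\le|z|^p\,\mathbf 1_{|z|>k}\le k^{-1}|z|^{p+1}.
\end{equation}
We first show that $f$ nearly solves a truncated static equation at every scale up to $\sqrt S$.

\begin{lemma}\label{static}
There is $A$, depending only on $d$ and $\|\nabla u_0\|_2$, such that for $L\ge1$, $0<s\le S$ and $k=Ls^{-\beta}$,
\begin{equation}\label{almost}
\|f_s-P_sF_k(f)\|_\infty\le A\big(L^{-1}+L^{p-1}D\big)s^{-\beta-1},\qquad \|f_s\|_\infty\le As^{-\beta-1}.
\end{equation}
\end{lemma}

\begin{proof}
For $\tau\in[t-s,t-s/2]$, the equation gives
\[
f_s-P_sF_k(f)=\Delta P_s\big(u(\tau)-f\big)-P_su_t(\tau)+P_s\big(F_k(u(\tau))-F_k(f)\big)+P_s(F-F_k)(u(\tau)).
\]
We average over $\tau$. We have $\|P_s\|_{L^2\to L^\infty}\lesssim s^{-\beta-1/2}$ and $\|\Delta P_s\|_{L^2\to L^\infty}\lesssim s^{-\beta-3/2}$. By \eqref{L2} and Cauchy--Schwarz, the averages of the first two terms are $O(Ds^{-\beta-1})$. Since $k^{p-1}=L^{p-1}/s$, the third term is $O(L^{p-1}Ds^{-\beta-1})$. By \eqref{trunc} and \eqref{morrey}, the average of the last term is at most $k^{-1}(2\pi s)^{-d/2}A_0\le A_0L^{-1}s^{-\beta-1}$.

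This proves the first bound. The second follows by taking $L=1$, for which $|F_k|\le s^{-\beta-1}$.
\end{proof}

For $\e>0$ we split $f_s=f_s^++f_s^-$, where $f_s^+=f_s\mathbf 1_{\{|f_s|>\e s^{-\beta-1}\}}$, and we set
\[
f^\pm=\int_0^SP_sf_s^\pm\,ds\in L^2 .
\]
The next lemma is a refined Sobolev inequality, proved by the level set method of \cite{CX}.

\begin{lemma}\label{small}
We have $\|f^-\|_{p+1}^{p+1}\le C_d\,\e^{p-1}\|\nabla f\|_2^2$.
\end{lemma}

\begin{proof}
Extend $f_s^-$ by zero for $s>S$. Given $\mu>0$, define $r$ by $\e r^{-\beta}/\beta=\mu/2$. Then $\|\int_r^\infty P_sf_s^-\,ds\|_\infty\le\mu/2$, so Chebyshev's inequality gives
\[
\big|\{|f^-|>\mu\}\big|\le\frac4{\mu^2}\Big(\int_0^r\|f_s\|_2\,ds\Big)^2 .
\]
Multiply by $\mu^p$ and integrate in $\mu$. Since $\mu^{p-1}=C\e^{p-1}/r$, we obtain
\[
\|f^-\|_{p+1}^{p+1}\lesssim\e^{p-1}\int_0^\infty\Big(\frac1r\int_0^r\|f_s\|_2\,ds\Big)^2dr .
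\]
Hardy's inequality and \eqref{calderon} finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bound}]
Let $X=\|f\|_{p+1}^{p+1}$ and $Y=\|\nabla f\|_2^2$. As $f$ is bounded, $F(f)\in L^2\cap L^{(p+1)/p}$, and
\[
X=\ip{F(f)}{e^{S\Delta}f}+\ip{F(f)}{f^-}+\ip{F(f)}{f^+}.
\]
By \eqref{L2} and $\|e^{S\Delta}\|_{L^2\to L^{p+1}}\lesssim S^{-1/2}$, we have $\|e^{S\Delta}f\|_{p+1}\le\|u(t_1)\|_{p+1}+C$. So the first term is at most $X^{p/(p+1)}(\|u(t_1)\|_{p+1}+C)$. By Lemma \ref{small}, the second is at most $C\e^{(p-1)/(p+1)}(X+Y)$.

The third term equals $\int_0^S\ip{P_sF(f)}{f_s^+}\,ds$. Let $\eta=A(L^{-1}+L^{p-1}D)$ and $k=Ls^{-\beta}$. On the set where $f_s^+\ne0$, Lemma \ref{static} gives $|P_sF_k(f)|\le(1+\eta/\e)|f_s|$. Using also \eqref{trunc} and the second bound in \eqref{almost}, we get
\[
\ip{P_sF(f)}{f_s^+}\le\Big(1+\frac\eta\e\Big)\|f_s\|_2^2+As^{-\beta-1}\int|f|^p\,\mathbf 1_{|f|>Ls^{-\beta}}\,dx .
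\]
The integral of $s^{-\beta-1}$ over $\{s:s^{-\beta}<|f(x)|/L\}$ is $|f(x)|/(\beta L)$. Hence
\[
\ip{F(f)}{f^+}\le\Big(1+\frac\eta\e\Big)Y+\frac A{\beta L}X .
\]

Choose $\e$ small, then $L$ large, and then $t_1$ close to $T$. This order is allowed because $A$ does not depend on $t_1$. We obtain, for every $t\in(t_1,T)$,
\[
X\le Y+\frac1{2d}(X+Y)+X^{\frac p{p+1}}\big(\|u(t_1)\|_{p+1}+C\big).
\]
On the other hand $Y=2E(f)+\frac{d-2}dX\le2E(u_0)+\frac{d-2}dX$. Therefore $\frac1dX\le C'(1+X^{p/(p+1)})$ with $C'$ independent of $t$. So $X$ and $Y$ are bounded on $(t_1,T)$, and they are bounded on $[0,t_1]$ by continuity.
\end{proof}

\section{Asymptotic decomposition}\label{sec:res}

We now complete the proof of Theorem \ref{main}. Assume $E_*>-\infty$. In this section constants may depend on the bound \eqref{bound}. If $T<\infty$, then \eqref{L2} and \eqref{bound} show that $u(t)$ has a weak limit $u^*\in\dot H^1$, and
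\begin{equation}\label{L2star}
\|u(t)-u^*\|_2\le(T-t)^{1/2}D(t).
\end{equation}
If $T=\infty$ we set $u^*=0$. Define
\[
z(t)=u(t)-u^*,\qquad \kappa(t)=K(u(t))-K(u^*).
\]

\begin{lemma}\label{profiles}
Every sequence $t_n\to T$ has a subsequence along which
\[
z(t_n)=\sum_{j=1}^JQ^j_{[\la_n^j,y_n^j]}+w_n,\qquad \|w_n\|_{p+1}\to0,
\]
with non-zero static solutions $Q^j$ and pairwise orthogonal parameters. Moreover
\begin{equation}\label{kappa}
\kappa(t_n)=\|\nabla w_n\|_2^2+o(1),\qquad E_*=E(u^*)+\sum_{j=1}^JE(Q^j)+\frac12\kappa(t_n)+o(1).
\end{equation}
\end{lemma}

\begin{proof}
Apply Proposition \ref{PD} to $z(t_n)$. Let $\phi\ne0$ be a profile, with parameters $(\la_n,y_n)$. Rescaling by these parameters divides $L^2$ norms by $\la_n$.

If $T<\infty$, then \eqref{L2star} forces $\la_n\to0$. If $T=\infty$, then $\la_n^2=o(t_n)$. Indeed, suppose $\la_n\ge c\sqrt{t_n}$ along a subsequence. For each fixed $t_1$ the rescalings of $u(t_1)$ tend weakly to $0$, so \eqref{L2} gives $\|\phi\|_2\le D(t_1)/c$. Letting $t_1\to\infty$ yields $\phi=0$, a contradiction.

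In both cases $t_n-\la_n^2\to T$, and the solutions
\[
U_n(\tau,x)=\la_n^{2\beta}u(t_n+\la_n^2\tau,\,y_n+\la_nx),\qquad -1\le\tau\le0,
\]
satisfy $U_n(0)\rightharpoonup\phi$ and $\|\partial_\tau U_n\|_{L^2L^2}\le D(t_n-\la_n^2)\to0$. Hence $U_n(\tau)\rightharpoonup\phi$ for each $\tau$, and so $F(U_n(\tau))\rightharpoonup F(\phi)$. Passing to the limit in the equation shows that $\phi$ is static.

By \eqref{gap} there are only finitely many non-zero profiles, so $\|w_n\|_{p+1}\to0$. The identities \eqref{kappa} follow from Proposition \ref{PD}, from $K(Q^j)=0$, and from the Brezis--Lieb lemma, which separates $u^*$ from $z(t_n)$.
\end{proof}

\begin{proposition}\label{noneck}
We have $\kappa(t)\to0$ as $t\to T$.
\end{proposition}

\begin{proof}
The function $v=u_t=\Delta u+F(u)$ is bounded in $\dot H^{-1}$, and $K(u)=-\ip vu$. By weak convergence, $\ip{v(t)}{u^*}\to-K(u^*)$. Thus $\kappa=-\ip vz+o(1)$.

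Fix $t_1$ and let $S=t-t_1$. From $z=e^{2S\Delta}z-2\int_0^S\Delta e^{2s\Delta}z\,ds$ and Cauchy--Schwarz,
\begin{equation}\label{pair}
|\ip{v(t)}{z(t)}|\lesssim\Big(\int_0^S\|e^{s\Delta}v(t)\|_2^2\,ds\Big)^{1/2}+\|\nabla e^{2S\Delta}z(t)\|_2 .
\end{equation}
The upper limit of the last term as $t\to T$ is $O(D(t_1))$. For $T<\infty$ this follows from \eqref{L2star}. For $T=\infty$ it follows from \eqref{L2} and $\|\nabla e^{2S\Delta}u(t_1)\|_2\to0$.

\emph{The case $d\ge4$.} Let $\frac1q=\frac12+\frac2d$, so that $q\ge1$. By H\"older, $\|F(u(t))-F(u(\tau))\|_q\lesssim\|u(t)-u(\tau)\|_2$. Also $\|e^{s\Delta}\|_{L^q\to L^2}+\|\Delta e^{s\Delta}\|_{L^2\to L^2}\lesssim s^{-1}$. Comparing $v(t)$ with $v(t-s)$, we find
\[
\|e^{s\Delta}v(t)\|_2\lesssim\|v(t-s)\|_2+\frac1s\int_{t-s}^t\|v(\tau)\|_2\,d\tau .
\]
By Hardy's inequality, the first term in \eqref{pair} is $O(D(t_1))$. Letting $t\to T$ and then $t_1\to T$ proves the claim.

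\emph{The case $d=3$.} We first find one sequence along which $\kappa\to0$. Recall that $\int_0^T\|v\|_2^2<\infty$. If $T<\infty$, choose $t_n\to T$ with $(T-t_n)\|v(t_n)\|_2^2\to0$ and use \eqref{L2star}. If $T=\infty$, choose $t_n\to\infty$ with $t_n\|v(t_n)\|_2^2\to0$ and use \eqref{pair}. Since $\kappa$ is bounded and continuous, its limit points at $T$ form an interval containing $0$.

By \eqref{kappa}, this interval lies in $2(E_*-E(u^*)-\Sigma)$, where $\Sigma$ is the set of finite sums of energies of static solutions. It suffices to show that $\Sigma$ has measure zero.

For each $J$, the map $(f_1,\dots,f_J)\mapsto\sum E(f_j)$ is a continuous polynomial on the separable real Hilbert space $(\dot H^1)^J$. Its Hessian is a compact perturbation of the identity. By Lyapunov--Schmidt reduction, its critical values near any critical point are critical values of a $C^\infty$ function of finitely many variables. These form a null set by Sard's theorem. Countably many such neighbourhoods cover the critical set, so $\Sigma$ is null.
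\end{proof}

Lemma \ref{profiles} and Proposition \ref{noneck} give \eqref{resolution} and $\sum_jE(Q^j)=E_*-E(u^*)$. Then \eqref{normlimit} follows from \eqref{gap} and orthogonality. If $T<\infty$ and $J=0$, then $u(t_n)\to u^*$ strongly, while the lifespan $T-t_n$ of $u(t_n)$ tends to $0$. This contradicts Proposition \ref{lwp}. Theorem \ref{main} is proved. \qed

\section{A solution without fixed profiles}\label{sec:counter}

In this section $d=4$, $F(u)=u^3$, and the solutions are real. We write $\jx=(1+|x|^2)^{1/2}$.

\subsection{A family of static solutions}

The conformal group, generated by translations, dilations, rotations and the Kelvin transform, acts on static solutions and preserves their energy. We rely on the following result.

\begin{theorem}[Musso--Wei \cite{MW}]\label{MW}
There is a sign-changing static solution $Q$ in $\R^4$ which is nondegenerate: every $Z\in\dot H^1$ with $\Delta Z+3Q^2Z=0$ is tangent at $Q$ to the conformal orbit of $Q$.
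\end{theorem}

\begin{lemma}\label{family}
There is a smooth family $Q_\theta$ of sign-changing static solutions of equal energy, with $\theta=(\theta_0,\bar\theta)$ near $0$ in $\R\times\R^n$, having the following properties. Put $V_\theta=3Q_\theta^2$, $L_\theta=-\Delta-V_\theta$ and $Z_j=\partial_{\theta_j}Q_\theta$, so that $L_\theta Z_j=0$.
\begin{enumerate}
\item[\rm(i)] At $\theta=0$, the functions $Z_0,\dots,Z_n$ are a basis of the kernel of $L_\theta$ in $\dot H^1$.
\item[\rm(ii)] $\int Q_\theta^3=\theta_0$, and hence $\int V_\theta Z_0=1$.
\item[\rm(iii)] Uniformly in $\theta$, for $j\ge1$ and $i,k\ge0$,
\begin{gather*}
|Q_\theta|+|Z_0|\lesssim\jx^{-2},\qquad |\nabla Z_0|+|Z_j|+|\partial_{\theta_i}Z_k|\lesssim\jx^{-3},\\
Z_0=\frac1{4\pi^2|x|^2}+O(|x|^{-3})\quad\text{as }|x|\to\infty .
\end{gather*}
\item[\rm(iv)] $\ip{Z_0}{Z_j}=0$ for $j\ge1$ and all $\theta$.
\end{enumerate}
\end{lemma}

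\begin{proof}
Let $\Pi:\R^4\to S^4\setminus\{N\}$ be the inverse stereographic projection of $x/\sqrt8$. Static solutions have the form $Q=W\cdot(q\circ\Pi)$, where $q$ is a smooth solution of the corresponding equation on $S^4$. So $Q=8q(N)|x|^{-2}+O(|x|^{-3})$. Comparison with $Q=(4\pi^2|x|^2)^{-1}*Q^3$ gives
\[
m:=\int Q^3=32\pi^2q(N).
\]

Take $Q$ from Theorem \ref{MW}. Apply Hopf's lemma in a ball contained in $\{q>0\}$ and touching $\{q=0\}$. This gives a point where $q=0$ and $\nabla q\ne0$. Rotations of $S^4$ are conformal and preserve nondegeneracy, so we may assume this point is $N$.

Choose infinitesimal conformal maps whose actions on $q$ give a basis of the kernel, and exponentiate their linear combinations. This yields a family $q_\theta$, smooth with values in $C^\infty(S^4)$, which satisfies (i). At $\theta=0$ we have $m=0$. We also have $dm\ne0$ there, since an infinitesimal rotation moves $N$ in the direction of $\nabla q(N)$. So we may choose coordinates with $\theta_0=m$. Then (ii) holds, and (iii) follows by expanding $q_\theta$ and its $\theta$-derivatives at $N$.

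By (iii), the pairings $\ip{Z_i}{Z_j}$ with $i\ge0$, $j\ge1$ converge absolutely. They are smooth in $\theta$, and the matrix $G=(\ip{Z_i}{Z_j})_{i,j\ge1}$ is invertible. Replace $\theta_1,\dots,\theta_n$ by first integrals of the vector field
\[
\partial_{\theta_0}-\sum_{i,j\ge1}(G^{-1})_{ij}\ip{Z_0}{Z_j}\,\partial_{\theta_i}
\]
which agree with them on $\{\theta_0=0\}$. This preserves (i)--(iii) and gives (iv).
\end{proof}

From now on $Q,V,L$ denote $Q_\theta,V_\theta,L_\theta$ at $\theta=0$. Since $|V|\lesssim\jx^{-4}$ and $\ip{LQ}Q<0$, the operator $L$ has finitely many negative eigenvalues $-\nu_1,\dots,-\nu_\ell$, with $\ell\ge1$. Let $Y_1,\dots,Y_\ell$ be orthonormal eigenfunctions. They are Schwartz functions, orthogonal to each $Z_j|_{\theta=0}$. Fix $\Psi_0,\dots,\Psi_n\in C_c^\infty$ with $\ip{Z_i|_{\theta=0}}{\Psi_j}=\delta_{ij}$.

By the implicit function theorem, every $u$ near $Q$ in $\dot H^1$ can be written uniquely, with $\theta$ small and depending smoothly on $u$, as
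\begin{equation}\label{decomp}
u=Q_\theta+g,\qquad \ip g{\Psi_j}=0\quad(0\le j\le n).
\end{equation}
We set $a=(\ip g{Y_l})_{l=1}^\ell$.

\begin{lemma}\label{linear}
If $|\theta|+\|\nabla g\|_2$ is small enough in \eqref{decomp}, then
\begin{gather}
c\|\nabla g\|_2^2-C|a|^2\le E(u)-E(Q)\le C\|\nabla g\|_2^2,\label{coerc}\\
\|g\|_{\dot H^s}\simeq\|\Delta u+u^3\|_{\dot H^{s-2}}\qquad\text{for } s\in\{1,\tfrac32\},\text{ provided } g\in\dot H^s .\label{ell}
\end{gather}
\end{lemma}

\begin{proof}
For $s=1,\frac32$, H\"older and Sobolev show that multiplication by a function $U\in L^2(\R^4)$ maps $\dot H^s$ to $\dot H^{s-2}$ with norm $O(\|U\|_2)$. By approximation this map is compact. We have
\[
\Delta u+u^3=-Lg+Ug,\qquad U=V_\theta-V+3Q_\theta g+g^2,\qquad \|U\|_2\lesssim|\theta|+\|\nabla g\|_2,
\]
and $E(u)-E(Q)=\frac12\ip{Lg}g+O\big((|\theta|+\|\nabla g\|_2)\|\nabla g\|_2^2\big)$. So it suffices to prove, for $g$ orthogonal to the $\Psi_j$, that
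\[
\|g\|_{\dot H^s}\lesssim\|Lg\|_{\dot H^{s-2}},\qquad \ip{Lg}g\ge c\|\nabla g\|_2^2-C|a|^2 .
\]

If the first inequality fails, compactness gives $g\ne0$ in $\dot H^s$, orthogonal to the $\Psi_j$, with $Lg=0$. Then $Vg\in L^{4/3}$, so $g\in\dot H^1$. This contradicts Lemma \ref{family}(i).

If the second fails, compactness gives $g\ne0$ in $\dot H^1$, orthogonal to all $\Psi_j$ and $Y_l$, with $\ip{Lg}g\le0$. The form is nonnegative on the orthogonal complement of the $Y_l$, so $Lg$ is a combination of the $Y_l$. Pairing with $Y_l$ gives $Lg=0$, and we reach the same contradiction.
\end{proof}

\subsection{The initial data}

We fix $\delta>0$ small, then $\sigma\in(0,\frac18]$ small, and then a large initial time $t_0$ with $\log t_0\in\pi\mathbb Z$. Implicit constants will not depend on $\delta,\sigma,t_0$, provided $t_0$ is large in terms of $\delta$ and $\sigma$. Put
\[
b(t)=t^{-\frac12+\sigma},\qquad c_0=\frac1{16\pi^2}.
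\]

For real $\omega$, the function
\[
\Phi_\omega(t,x)=\frac1{\pi^2\Gamma(1-i\omega)}\int_{\R^4}e^{ix\cdot\xi-t|\xi|^2}|\xi|^{-2-2i\omega}\,d\xi
\]
solves the linear heat equation, and $\Phi_\omega(t,0)=t^{-1+i\omega}$. Let $\varphi=c_0\delta\operatorname{Im}\partial_\omega\Phi_\omega|_{\omega=1}$. Then
\begin{equation}\label{phi0}
\varphi(t,0)=c_0\delta\,\frac{\log t\,\cos(\log t)}t .
\end{equation}
Since $|\hat\varphi(t,\xi)|\lesssim(1+|\log|\xi||)|\xi|^{-2}e^{-t|\xi|^2}$, for $t\ge t_0$ we have
\begin{equation}\label{phi}
\|\varphi\|_{\dot H^s}\lesssim t^{-s/2}\log t\quad(s=\tfrac23,1),\qquad
\|\varphi\|_\infty+t^{1/2}\|\nabla\varphi\|_\infty\lesssim t^{-1}\log t .
\end{equation}

The functions $\Psi_j,Y_l$ are linearly independent, so we can fix a dual family in $C_c^\infty$. For $\alpha\in\R^\ell$ with $|\alpha|\le b(t_0)$, there is a unique combination $r_\alpha$ of this dual family such that
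\begin{equation}\label{data}
u(t_0)=Q+\varphi(t_0)+r_\alpha
\end{equation}
has $\theta=0$ and $a=\alpha$ in \eqref{decomp}. Its coefficients are affine in $\alpha$ and are $O(b(t_0))$.

Let $u$ be the solution with data \eqref{data} at time $t_0$. These data are bounded and lie in $L^3$, so Duhamel's formula shows that $u$ is also continuous in $L^3$. We consider intervals $[t_0,t_1]$ on which
\begin{equation}\label{boot}
|\theta|\le2\delta,\qquad \|\nabla g\|_2+\|g\|_3\le\delta,\qquad |a|\le b .
\end{equation}
The first two inequalities are strict at $t_0$.

\begin{proposition}\label{bootprop}
If \eqref{boot} holds on $[t_0,t_1]$, then on this interval
\begin{gather}
\|\nabla g\|_2\lesssim b,\qquad \|g\|_3\lesssim b^{2/3},\label{decay}\\
|\bar\theta(t)|\le\frac\delta4,\qquad |\theta_0(t)-\delta\sin(\log t)|\le\frac\delta4 .\label{law}
\end{gather}
Moreover $\frac d{dt}|a|^2>0$ at any time when $|a|=b$.
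\end{proposition}

\subsection{Proof of Proposition \ref{bootprop}}

Let $h=g-\varphi$, and let dots denote time derivatives. With $\mathcal N=3Q_\theta g^2+g^3$, the equation can be written in either of the forms
\begin{equation}\label{geq}
g_t+\sum_{i\ge0}\dot\theta_iZ_i=-L_\theta g+\mathcal N,\qquad
h_t+\sum_{i\ge0}\dot\theta_iZ_i=-L_\theta h+V_\theta\varphi+\mathcal N .
\end{equation}

\medskip\noindent\emph{Step 1: decay.} We use Fourier splitting, in the spirit of \cite{Scho}. Duhamel's formula for $u$ and for $Q$ gives
\[
h(t)=Q-Q_{\theta(t)}+e^{(t-t_0)\Delta}r_\alpha+\int_{t_0}^te^{(t-s)\Delta}\big(u(s)^3-Q^3\big)\,ds .
\]
By \eqref{boot}, the functions $u^3-Q^3$, $\Delta(Q-Q_\theta)$ and $\Delta r_\alpha$ are all $O(\delta)$ in $L^1$. Therefore
\begin{equation}\label{fourier}
|\hat h(t,\xi)|\lesssim\delta|\xi|^{-2}.
\end{equation}
Now $u_t=\Delta\varphi+\Delta h+(u^3-Q_\theta^3)$, and the last term is bounded in $L^1$. By \eqref{phi} and \eqref{fourier}, the part of $u_t$ with $|\xi|\le\rho$ has $\dot H^{-1}$ norm $O(t^{-1/2}\log t+\rho)$. So \eqref{ell} gives, for any $\rho>0$,
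\begin{equation}\label{split}
\|\nabla g\|_2\lesssim\rho^{-1}\|u_t\|_2+\rho+t^{-1/2}\log t .
\end{equation}

Let $e(t)=E(u(t))-E(Q)$. By \eqref{coerc}, $e(t_0)\le C_0b(t_0)^2$ for a fixed constant $C_0\ge1$. Whenever $e\ge C_0b^2$, we have $\|\nabla g\|_2\gtrsim b$. Taking $\rho=t^{-\sigma/2}b$ in \eqref{split}, we then find
\[
-\dot e=\|u_t\|_2^2\gtrsim\rho^2b^2=t^{-2+3\sigma}.
\]
For large $t_0$ this exceeds $|\frac d{dt}C_0b^2|$, which is at most $C_0t^{-2+2\sigma}$. Hence $e\le C_0b^2$ throughout. By \eqref{coerc}, $|a|\le b$ and \eqref{dissip}, we obtain
\begin{equation}\label{utdecay}
\|\nabla g\|_2+\|\nabla h\|_2\lesssim b,\qquad \int_t^{t_1}\|u_t\|_2^2\,ds=e(t)-e(t_1)\lesssim b(t)^2 .
\end{equation}
Splitting at $|\xi|=b$ and using \eqref{fourier}, we get
\[
\|h\|_3\lesssim\|h\|_{\dot H^{2/3}}\lesssim b^{2/3}+b^{-1/3}\|\nabla h\|_2\lesssim b^{2/3}.
\]
Together with \eqref{phi}, this proves \eqref{decay}.

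\medskip\noindent\emph{Step 2: the unstable modes and the error terms.} Differentiating the orthogonality conditions in \eqref{decomp} gives $\sum_i\dot\theta_i\ip{Z_i}{\Psi_j}=\ip{u_t}{\Psi_j}$. Hence $|\dot\theta|\lesssim\min(\|u_t\|_2,b)$.

Pair the first equation in \eqref{geq} with $Y_l$. Since $\ip{Z_i}{Y_l}=O(\delta)$, we get $\dot a_l=\nu_la_l+O(\delta b)$. For small $\delta$, this gives $\frac d{dt}|a|^2>0$ when $|a|=b$.

Next define
\[
\mu(t)=t^{-1/4}\|u_t\|_2+b^3 .
\]
By \eqref{utdecay}, the integral of $\|u_t\|_2$ over $[t,2t]\cap[t_0,t_1]$ is $O(t^\sigma)$. Since $\sigma\le\frac18$, summing over dyadic intervals gives
\begin{equation}\label{mu}
\int_{t_0}^{t_1}\mu\,dt\lesssim t_0^{-1/8}.
\end{equation}
We also have $b^{2/3}\le t^{-1/4}$, so
\begin{equation}\label{err1}
|\dot\theta|\big(\|g\|_3+\|h\|_3+t^{-1/2}\big)\lesssim\mu .
\end{equation}
By \eqref{ell} with $s=\frac32$ and interpolation, for almost every $t$,
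\[
\|g\|_8^2\lesssim\|u_t\|_{\dot H^{-1/2}}^2\le\|u_t\|_{\dot H^{-1}}\|u_t\|_2\lesssim b\|u_t\|_2 .
\]
Therefore
\begin{equation}\label{err2}
\int|\mathcal N|\jx^{-2}\,dx\lesssim\|g\|_8^2+\|g\|_4^3\lesssim\mu .
\end{equation}

\medskip\noindent\emph{Step 3: the parameters $\bar\theta$.} For $j\ge1$, the functions $Z_j$ and $\partial_{\theta_i}Z_j$ are bounded in $L^{3/2}\cap L^2$. Pair the first equation in \eqref{geq} with $Z_j$. Using $L_\theta Z_j=0$, Lemma \ref{family}(iv), \eqref{err1} and \eqref{err2}, we obtain
\[
\frac d{dt}\ip g{Z_j}+\sum_{i\ge1}G_{ij}\dot\theta_i=O(\mu).
\]
So the corrected parameter $\vartheta=\bar\theta+G^{-1}(\ip g{Z_j})_{j\ge1}$ satisfies
\begin{equation}\label{vartheta}
|\vartheta-\bar\theta|\lesssim\|g\|_3,\qquad |\dot\vartheta|\lesssim\mu .
\end{equation}
Since $\bar\theta(t_0)=0$, \eqref{mu} gives $|\bar\theta|\lesssim t_0^{-1/8}$. This proves the first bound in \eqref{law}.

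\medskip\noindent\emph{Step 4: the parameter $\theta_0$.} The function $Z_0$ is not in $L^2$, so we truncate it at a radius determined by the time of observation. Fix $\tau\in[t_0,t_1]$ and put $R=\sqrt\tau$. Let $\chi\in C_c^\infty(B_2)$ equal $1$ on $B_1$, and set
\[
\zeta(t)=\chi(\cdot/R)\,Z_0\big|_{\theta=\theta(t)},\qquad t_0\le t\le\tau .
\]
By Lemma \ref{family}(iii), $|\zeta_t|\lesssim|\dot\theta|\jx^{-3}$. Pair the second equation in \eqref{geq} with $\zeta$ and use \eqref{err1} and \eqref{err2}. This gives
\begin{equation}\label{mass}
\frac d{dt}\ip h\zeta+\sum_{i\ge0}\dot\theta_i\ip{Z_i}\zeta=\ip{V_\theta\varphi}\zeta-\ip h{L_\theta\zeta}+O(\mu).
\end{equation}
We integrate over $[t_0,\tau]$ and treat the terms in turn.

\smallskip
\emph{The forcing term.} We have $\int V_\theta Z_0=1$, $|V_\theta Z_0|\lesssim\jx^{-6}$ and $R^2\ge t$. So \eqref{phi} gives $\ip{V_\theta\varphi}\zeta=\varphi(t,0)+O(t^{-3/2}\log t)$. By \eqref{phi0} and $\sin(\log t_0)=0$,
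\begin{equation}\label{forcing}
\int_{t_0}^\tau\ip{V_\theta\varphi}\zeta\,dt=c_0\delta\log\tau\,\sin(\log\tau)+O(1).
\end{equation}

\smallskip
\emph{The modulation terms.} For $i\ge1$, Lemma \ref{family}(iii) and (iv) give $\ip{Z_i}\zeta=O(R^{-1})$. By \eqref{err1}, these terms are $O(\mu)$. For $i=0$, Lemma \ref{family}(iii) gives
\[
\ip{Z_0}\zeta=c_0\log\tau+\gamma_R(\theta_0,\bar\theta),
\]
where $\gamma_R$ is bounded in $C^1$ uniformly in $R$. Let $\Lambda(\theta_0,\vartheta)=\int_0^{\theta_0}\gamma_R(y,\vartheta)\,dy$. By \eqref{vartheta} and \eqref{err1},
\[
\dot\theta_0\,\gamma_R(\theta_0,\bar\theta)=\frac d{dt}\Lambda(\theta_0,\vartheta)+O(\mu).
\]
Since $\theta_0(t_0)=0$, we conclude that
\begin{equation}\label{modul}
\int_{t_0}^\tau\sum_{i\ge0}\dot\theta_i\ip{Z_i}\zeta\,dt=c_0\,\theta_0(\tau)\log\tau+O(1).
\end{equation}

\smallskip
\emph{The terms containing $h$.} Split $h=h^{\rm lo}+h^{\rm hi}$ at $|\xi|=1/R$, and note that $1/R\le b(t)\le1$. Use \eqref{fourier} for $|\xi|\le b(t)$ and \eqref{utdecay} for $|\xi|>b(t)$. This yields
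\[
\|h^{\rm lo}(t)\|_\infty\lesssim\delta R^{-2},\qquad \|h^{\rm hi}(t)\|_2^2\lesssim\delta^2\log\big(Rb(t)\big)+1 .
\]
Since $L_\theta Z_0=0$, the function $L_\theta\zeta$ is $O(R^{-4})$ and is supported in $R\le|x|\le2R$. Hence $|\ip h{L_\theta\zeta}|\lesssim R^{-2}\sqrt{\log\tau}$, and its integral over $[t_0,\tau]$ is $O(\sqrt{\log\tau})$.

At $t=t_0$ we have $\ip h\zeta=\ip{r_\alpha}\zeta=O(1)$. At $t=\tau$ we have $Rb(\tau)=\tau^\sigma$. Since $\|\zeta\|_1\lesssim R^2$ and $\|\zeta\|_2\lesssim\sqrt{\log\tau}$,
\[
|\ip{h(\tau)}{\zeta(\tau)}|\lesssim\delta\sqrt\sigma\,\log\tau+\sqrt{\log\tau}.
\]

\smallskip
Inserting these bounds, \eqref{forcing} and \eqref{modul} into the integral of \eqref{mass}, and dividing by $c_0\log\tau$, we arrive at
\[
|\theta_0(\tau)-\delta\sin(\log\tau)|\lesssim\delta\sqrt\sigma+(\log t_0)^{-1/2}.
\]
For $\sigma$ small and then $t_0$ large, this is the second bound in \eqref{law}. \qed

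\subsection{Proof of Theorem \ref{counter}}

Proposition \ref{bootprop} strictly improves the first two inequalities in \eqref{boot}. So they persist as long as $u$ exists and $|a|\le b$.

The solution cannot blow up while \eqref{boot} holds. Otherwise $u(t)$ and its weak limit $u^*$ would lie within $O(\delta)$ of $Q$ in $\dot H^1$. But Theorem \ref{main} and \eqref{gap} would give $\liminf_{t\to T}\|\nabla(u(t)-u^*)\|_2\ge\|\nabla W\|_2$.

Suppose that for every $\alpha$ in the closed ball $|\alpha|\le b(t_0)$ there is a first time $t(\alpha)$ at which $|a|=b$. At that time $|a|^2-b^2$ has positive derivative, by Proposition \ref{bootprop} and because $b$ decreases. With continuous dependence, this shows that $t(\alpha)$ is continuous in $\alpha$. On the boundary of the ball $t(\alpha)=t_0$. Then
\[
\alpha\mapsto\frac{b(t_0)}{b(t(\alpha))}\,a(t(\alpha))
\]
is a continuous retraction of the ball onto its boundary, which is impossible.

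So for some $\alpha$ the solution is global and satisfies \eqref{decay} and \eqref{law} on $[t_0,\infty)$. We translate time so that it starts at $0$. Its datum is within $O(b(t_0))$ of $Q$, which is as small as we wish. Since $g\to0$ in $\dot H^1$ and $\theta$ stays in a compact set, (i) holds. By \eqref{law}, $\theta_0$ takes values above $\delta/2$ and below $-\delta/2$ at arbitrarily large times. It therefore also vanishes at arbitrarily large times. Lemma \ref{family}(ii) now gives (ii).

Finally, suppose that \eqref{fixed} holds, and let $u(t_n)\to\tilde Q\ne0$ with $t_n\to\infty$. Then $J\ge1$. Undo the $j$-th symmetry in \eqref{fixed} at time $t_n$. By orthogonality, the transformed $u(t_n)$ converge weakly to $Q^j\ne0$. If $(\la_j(t_n),y_j(t_n))$ left every compact subset of $(0,\infty)\times\R^4$ along a subsequence, this weak limit would be $0$, because $u(t_n)$ converges strongly.

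Thus all the parameters stay in a compact set. Orthogonality then forces $J=1$, and $\tilde Q=c\,(Q^1\circ O)_{[\la,y]}$ for some $c,O,\la,y$. Consequently $\int\tilde Q^3=c\la\int|Q^1|^2Q^1$. Applying this to $\tilde Q=Q'$ and to $\tilde Q=Q''$ contradicts (ii). This proves (iii). \qed

\section{Decay and blow-up thresholds}\label{sec:cor}

\begin{proof}[Proof of Corollary \ref{cor}]
(a) Suppose $\liminf\|\nabla u(t)\|_2<\|\nabla W\|_2$. Then we are in case (II) of Theorem \ref{main}. By \eqref{normlimit} and \eqref{gap}, $J=0$. Hence $T=\infty$, $u^*=0$ and $u(t)\to0$. The converse is clear.

(b) We may assume $u_0\ne0$. By \eqref{gap}, a non-zero static solution with energy at most $E(W)$ has the same kinetic energy as $W$. So $u_0$ is not static, and $E(u(t))<E(W)$ for $t>0$. By \eqref{Sob}, $\|\nabla f\|_2=\|\nabla W\|_2$ implies $E(f)\ge E(W)$. Thus $\|\nabla u(t)\|_2-\|\nabla W\|_2$ never changes sign.

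If it is negative, \eqref{Sob} gives $\|\nabla u(t)\|_2^2\le dE(u(t))$, and (a) applies. If it is positive and $T=\infty$, then \eqref{normlimit} gives $\lim\|\nabla u(t)\|_2^2=dE_*<\|\nabla W\|_2^2$, a contradiction.

(c) By the maximum principle $u\ge0$. The $Q^j$ are weak limits of rescalings of $u(t_n)$, so they are nonnegative. By \cite{CGS}, each is of the form $W_{[\la,y]}$. Hence $J=(E_*-E(u^*))/E(W)$ does not depend on the sequence.

Consider the infimum, over all parameters, of $\|\nabla(u(t)-u^*-\sum_jW_{[\la_j,y_j]})\|_2$ plus the reciprocals of the quantities in \eqref{orth}. It tends to $0$ along a subsequence of every sequence $t_n\to T$, hence as $t\to T$. Choosing almost minimizing parameters proves (c).

(d) Here $\sum_jE(Q^j)=E_*<2E(W)$. If $E_*=0$, then $u(t)\to0$. Otherwise $J=1$ for every sequence, and $Q^1$ does not change sign, so $Q^1=\pm W_{[\la,y]}$. Thus the distance from $u(t)$ to the union of the sets $\{W_{[\la,y]}\}$ and $\{-W_{[\la,y]}\}$ tends to $0$. These two sets are a positive distance apart in $L^{p+1}$. By continuity of $u$, the sign is eventually constant.
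\end{proof}

\end{document}
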